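\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.7cm,a4paper]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\roman*)}}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\M}{\mathcal M}
\newcommand{\bk}{\mathbf k}
\newcommand{\df}{\mathfrak d}
\newcommand{\I}{\mathfrak I}
\newcommand{\p}{\partial}
\newcommand{\wt}{\widetilde}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\wto}{\rightharpoonup}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Stability of confluent multi-lumps]{Orbital stability of multi-lump solutions of the KP-I equation in the confluent case}
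\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
When several spectral parameters of a multi-lump solution of the KP-I equation coincide, the corresponding lumps share one velocity, and they form bound states or scatter anomalously. We prove that all such solutions are orbitally stable in $L^2(\R^2)$ and in the energy space. The bound is linear in the perturbation, and it is uniform in time, in the positions of the lumps, and as the spectral parameters collide. The proof removes the eigenvalues of the nonstationary Schr\"odinger operator by a B\"acklund transformation and inverts this transformation with estimates that survive the collision. It also yields a sharp bound for the eigenvalues, counted with multiplicity, in terms of the mass, with all cases of equality and a quadratic remainder.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns real solutions of the Kadomtsev--Petviashvili I equation (KP-I)
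\begin{equation}\label{kp}
u_t+u_{xxx}+6uu_x-3\p_x^{-1}u_{yy}=0,\qquad t\in\R,\quad X=(x,y)\in\R^2 .
\end{equation}
The flow conserves the mass and the Hamiltonian,
\[
M(u)=\int u^2,\qquad H(u)=\int \frac12u_x^2+\frac32(\p_x^{-1}u_y)^2-u^3 .
\]
The energy space $E$ is defined by the norm $\|u\|_E^2=\|u\|_2^2+\|u_x\|_2^2+\|\p_x^{-1}u_y\|_2^2$. Global solutions in smaller spaces were constructed by Molinet, Saut, and Tzvetkov \cite{MST} and by Kenig \cite{Ke}. Ionescu, Kenig, and Tataru \cite{IKT} proved global well-posedness in $E$, and Guo and Molinet \cite{GM} showed that uniqueness there is unconditional.

The localized solitons of KP-I are rational functions called lumps \cite{MZBIM,SA}. Let $\C^\pm=\{\pm\im k>0\}$, and put
\[
\theta_k=ikx-ik^2y,\qquad z_k=x-2ky .
\]
Take $\omega_j\in\C^-$ and polynomials $q_j$ such that the functions $\Psi_j$ below are linearly independent, and define
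\begin{equation}\label{gram}
Q=2\p_x^2\log\det\Bigl(\int_{-\infty}^x\overline{\Psi_j}\Psi_l\,dx'\Bigr)_{j,l},
\qquad \Psi_j=q_j(\p_\omega)e^{\theta_\omega}\big|_{\omega=\omega_j}.
\end{equation}
Replacing $\theta_\omega$ by $\theta_\omega+4i\omega^3t$ produces a solution of \eqref{kp}; see \cite{MS,ACTV}.

Suppose that $\bk=(k_1,\dots,k_N)\in(\C^+)^N$ has distinct entries and $\gamma\in\C^N$. The choice $\omega_j=\bar k_j$, $\Psi_j=(z_{\omega_j}+\gamma_j)e^{\theta_{\omega_j}}$ gives the \emph{classical $N$-lump} $Q_{\bk,\gamma}$. It evolves by $\gamma_j\mapsto\gamma_j+12\omega_j^2t$, and its $j$th lump has velocity $(12|k_j|^2,12\re k_j)$.

We speak of the \emph{confluent case} when some of the $k_j$, and hence some of the velocities, coincide. In \eqref{gram} this corresponds to repeated $\omega_j$ or to polynomials of higher degree. The dynamics is then quite different. There are travelling bound states of several lumps \cite{PS}, and there are solutions whose lumps separate like fractional powers of $t$ \cite{GPS,VA,ACTV,YY,CZ}.

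To treat all cases together, let $\bk\in(\C^+)^N$ be arbitrary, and let $\M(\bk)$ be the set of $L^2$ limits of classical $N$-lumps $Q_{\bk^n,\gamma^n}$ with $\bk^n\to\bk$. For $K\subset\C^+$ set
\[
\M_N(K)=\bigcup_{\bk\in K^N}\M(\bk),\qquad \M_N=\M_N(\C^+).
\]
By Theorem \ref{thm:static} below, every nonzero function \eqref{gram} lies in some $\M_N$, and $Q\in\M(\bk)$ determines the \emph{spectral polynomial} $p_Q(k)=p_\bk(k):=\prod_j(k-k_j)$. We write $|p|$ for the Euclidean norm of the coefficients of a polynomial $p$.

\begin{defn}[Orbital stability]
Let $\mathcal Y$ be $L^2$ or $E$. A multi-lump $Q_0\in\M_N$ is orbitally stable in $\mathcal Y$ if each $\varepsilon>0$ admits $\delta>0$ with the following property. If $u$ solves \eqref{kp} with data $u_0\in E$ and $\|u_0-Q_0\|_{\mathcal Y}<\delta$, then for each $t\in\R$ some $Q(t)\in\M_N$ satisfies
\[
\|u(t)-Q(t)\|_{\mathcal Y}+|p_{Q(t)}-p_{Q_0}|<\varepsilon .
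\]
\end{defn}

De Bouard and Saut \cite{dBS1,dBS2} constructed ground states of KP-I and proved that the set of ground states is stable. Liu and Wei \cite{LW} proved that the single lump is nondegenerate, has Morse index one, and is orbitally stable in $E$. Liu, Wei, and Yang \cite{LWY} classified the travelling waves of lump type and identified the ground state with the lump. We are not aware of a stability theorem in the literature for $N\ge2$, or of one in $L^2$.

The confluent case resists the usual methods. The lumps need not separate, so the solution cannot be treated as a sum of distant solitons. They need not stay together either, so there is no compact orbit around which to linearize. Moreover, the coordinates $(\bk,\gamma)$ break down at a collision.

We therefore work with the nonstationary Schr\"odinger operator $i\p_y+\p_x^2+u$, which is the Lax operator of KP-I \cite{FA}. Conjugating it by $e^{\theta_k}$ gives the pencil
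\[
L_k(u)=i\p_y+\p_x^2+2ik\p_x+u .
\]
In Section \ref{sec:det} we define the nonreal eigenvalues of this pencil, with their algebraic multiplicities, for every $u\in L^2$.

B\"acklund and Miura transformations have led to $L^2$ stability theorems in one dimension since \cite{MV,MP}. Our starting point is the recent paper of Shen, Wu, and Yang \cite{SWY} on the algebraic soliton of the derivative NLS equation. They remove an eigenvalue, use the mass shift and the conservation laws to keep the remainder small, and invert the transformation in a limit where the spectral data degenerate. Their inversion is first carried out locally and is then made global by the mass identity. We apply this scheme in two dimensions to a different degeneration, the collision of eigenvalues.

We prove the following.

\begin{thm}\label{thm:main}
For every $N\ge1$ we have $\M_N\subset E$, and every element of $\M_N$ is orbitally stable in $L^2$ and in $E$. More precisely, for each compact $K\subset\C^+$ there are $C,\delta_0>0$, depending only on $N$ and $K$, such that the following holds for $\mathcal Y=L^2$ and for $\mathcal Y=E$. If $Q_0\in\M_N(K)$, $u_0\in E$, and $\delta:=\|u_0-Q_0\|_{\mathcal Y}\le\delta_0$, then for each $t\in\R$ there is $Q(t)\in\M_N$ with
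\[
\|u(t)-Q(t)\|_{\mathcal Y}+|p_{Q(t)}-p_{Q_0}|\le C\delta .
\]
\end{thm}

This rests on a time-independent result.

\begin{thm}\label{thm:static}
Let $u\in L^2(\R^2)$ be real. Let $k_1,\dots,k_N\in\C^+$ be eigenvalues of $L_k(u)$, each listed at most as often as its algebraic multiplicity. Put
\[
\df=M(u)-16\pi\sum_{j=1}^N\im k_j .
\]
\begin{enumerate}
\item We have $\df\ge0$, with equality if and only if $u\in\M(\bk)$.
\item The union of the sets $\M_N$ consists exactly of the nonzero functions \eqref{gram}. Each $\M_N$ is a real-analytic submanifold of $L^2$ of dimension $4N$.
\item For each compact $K\subset\C^+$ there are $C,\delta_0>0$, depending only on $N$ and $K$, such that if $\bk\in K^N$ and $\df\le\delta_0^2$, then some $Q\in\M_N$ satisfies $\|u-Q\|_2+|p_Q-p_\bk|\le C\df^{1/2}$.
\end{enumerate}
\end{thm}

\begin{remark}
The constants do not depend on the gaps $|k_j-k_l|$ or on the distances between the lumps. In the $L^2$ statement the hypothesis $u_0\in E$ serves only to provide a solution, and the size of $\|u_0\|_E$ plays no role. The spectral polynomial of $Q(t)$ may differ from that of $Q_0$ by $O(\delta)$; we do not claim that $Q(t)$ can be chosen with $p_{Q(t)}=p_{Q_0}$.
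\end{remark}

\begin{remark}[Bound states]
Translations alone do not suffice as modulation parameters. A travelling wave in $\M_N$ with $N\ge2$ is a limit in $E$ of classical $N$-lumps by Lemma \ref{lem:energy}, and each of these splits into $N$ single lumps as $t\to\infty$ by Lemma \ref{lem:lumps}. Thus such a bound state is unstable modulo translations, and Theorem \ref{thm:main} shows that it can leave its orbit only along $\M_N$.
\end{remark}

\subsection{Outline of the proof of Theorem \ref{thm:main}}
We first show that multiple eigenvalues split under generic perturbations. For a test function $u$ with $N$ simple eigenvalues, a B\"acklund transformation removes all of them and leaves a potential of mass $\df$. This proves $\df\ge0$.

When $\df$ is small we invert the transformation. We regard the norming constants as a point of a Grassmannian, which stays compact when eigenvalues collide; this viewpoint is borrowed from Wilson \cite{Wi}. It shows that $u$ is locally within $O(\df^{1/2})$ of a multi-lump. The mass identity makes local convergence global, as in \cite{SWY}, and this identifies the cases of equality.

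Next we prove that almost extremal potentials split into distant clusters, each of which is a multi-lump. Factorization of a determinant along profiles, and the gluing of distant multisolitons, were used in one dimension by Killip and Vi\c san \cite{KV}; see also \cite{BP}. Here we must also exclude spreading to large scales, where the operator becomes a $\bar\p$ operator for which $L^2$ is critical, as in \cite{NRT}.

The linear rate in the local estimate forces the Hessian of $\df$ to be nondegenerate transversally to $\M_N$; a finite-dimensional principle of this kind is in \cite{RB}. Since the dimension $4N$ is additive over clusters, the nondegeneracy is uniform, and Theorem \ref{thm:static}(iii) follows in the manner of Bianchi and Egnell \cite{BE}. For the cubic NLS and mKdV equations, uniform stability with multiple eigenvalues was proved by Koch and Tataru \cite{KT} by other means.

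Finally, the eigenvalues and the mass are conserved, and hence so is $\df$. A second conserved functional, built from $H$, gives the estimate in $E$.

\subsection{Organization of the paper}
Section \ref{sec:prelim} sets up the determinant, the B\"acklund transformation, and the Jost functions. Theorem \ref{thm:static} is proved in Section \ref{sec:spec}, and Theorem \ref{thm:main} in Section \ref{sec:main}.

\section{Preliminaries}\label{sec:prelim}

We write $\jb{f,g}=\int f\bar g$ and $\jb X=(1+|X|^2)^{1/2}$. The class $S^\nu$ consists of the smooth functions with $|\nabla^nf|\lesssim_n\jb X^{\nu-n}$ for all $n$. A formula such as $f=z_k^{-d}(c+S^{-1})$ is understood for large $|X|$. The Schatten classes and their weak versions are $\I_p$ and $\I_{p,\infty}$. Potentials are real unless stated otherwise.

\subsection{The perturbation determinant}\label{sec:det}
Let $k\notin\R$ and $P_k(\xi,\eta)=\eta+\xi^2+2k\xi$, so that $L_k(u)=-P_k(D)+u$. The symbol $P_k$ vanishes only at the origin, $|P_k|\approx|P_i|$ locally uniformly in $k$, and the set $\{|P_k|<t\}$ has measure $\pi t^2/(2|\im k|)$. Put $\Lambda_k=|P_k(D)|^{-1/2}$ and $\mathcal X=\Lambda_iL^2$. Cwikel's inequality \cite[Theorem 4.2]{Si} gives
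\begin{equation}\label{cwikel}
\|f\Lambda_k\|_{\I_{4,\infty}}\lesssim|\im k|^{-1/4}\|f\|_4 .
\end{equation}
Hence $S^{-1}\subset\mathcal X\subset L^4$, and $L_k(u):\mathcal X\to\mathcal X^*$ is bounded for $u\in L^2$. Kernels are always taken in $\mathcal X$. Define
\[
B(k;u)=\frac{|P_k|}{P_k}(D)\,\Lambda_ku\Lambda_k,\qquad a(k;u)={\det}_3\bigl(1-B(k;u)\bigr).
\]
By \eqref{cwikel}, $\|B\|_{\I_3}\lesssim\|B\|_{\I_{2,\infty}}\lesssim|\im k|^{-1/2}\|u\|_2$. A bounded invertible multiplier conjugates $B$ to $(|P_i|/P_k)(D)\Lambda_iu\Lambda_i$, which is holomorphic in $k$. The \emph{eigenvalues} of $L_k(u)$ are the zeros of $a(\cdot;u)$, and the \emph{algebraic multiplicity} of an eigenvalue is the order of the zero.

The next lemma collects standard facts on regularized determinants \cite[Chapter 9]{Si} and holomorphic Fredholm families \cite{GS}. The expansion in (iii) is the Schur complement formula.

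\begin{lem}\label{lem:det}
\begin{enumerate}
\item The function $a$ is holomorphic on $(\C\setminus\R)\times L^2(\R^2;\C)$ and invariant under translations of $u$. It is bounded and Lipschitz for $k$ in a compact set and $u$ in a bounded set. If $\|u\|_2^2\le|\im k|$, then $|a(k;u)-1|\lesssim|\im k|^{-3/2}\|u\|_2^3$.
\item We have $a(k_0;u)=0$ if and only if $\ker L_{k_0}(u)\ne0$. The order of the zero is at least the dimension of the kernel, and at least the length of any Jordan chain of the pencil.
\item Let $m_1,\dots,m_g$ and $m_1^*,\dots,m_g^*$ be bases of $\ker L_{k_0}(u)$ and $\ker L_{\bar k_0}(u)$. Then, for some $c\ne0$,
\[
a(k_0+s;u+h)=c\det\bigl(\jb{(2is\p_x+h)m_j,m_l^*}\bigr)_{j,l}+O\bigl((|s|+\|h\|_2)^{g+1}\bigr).
\]
In particular, a simple zero depends holomorphically on $u$, and its differential is a nonzero multiple of $h\mapsto\jb{hm_1,m_1^*}$.
\end{enumerate}
\end{lem}

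By (i), if $u_n$ is bounded in $L^2$, then a subsequence of $a(\cdot;u_n)$ converges locally uniformly on $\C^+$ to a function that is not identically zero. Hurwitz's theorem therefore applies to such sequences.

\begin{lem}\label{lem:factor}
Let $u_n$ be bounded in $L^2$. The following limits hold locally uniformly on $\C^+$.
\begin{enumerate}
\item If $u_n\wto0$ and $U\in L^2$, then $a(\cdot;U+u_n)-a(\cdot;U)a(\cdot;u_n)\to0$.
\item If $u_n(\cdot+X_n)\wto0$ for every sequence $X_n\in\R^2$, then $a(\cdot;u_n)\to1$.
\end{enumerate}
\end{lem}

\begin{proof}
By Vitali's theorem it suffices to treat a fixed $k$ with $\im k$ large. We omit $k$ from the notation.

(i) For $F\in L^2$ we have $f=\Lambda F\in L^4$, so the operator $\Lambda f$ is compact by \eqref{cwikel}. Thus $\Lambda u_n\Lambda F=(\Lambda f)u_n\to0$. Hence $B(u_n)$ and its adjoint tend to zero strongly, and $B(U)B(u_n)$ and $B(u_n)B(U)$ tend to zero in $\I_{3/2}$. In the series $\log a=-\sum_{l\ge3}l^{-1}\tr B^l$ for $U+u_n$, every mixed term contains one of these products. This proves (i).

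(ii) The $L^6$ Strichartz estimate and interpolation give $\|f\|_4\lesssim\|\jb{\eta+\xi^2}^{2/5}\hat f\|_2$; see \cite[Section 2.6]{Ta}. So the part of $\Lambda$ with $|P|>R$ has norm $O(R^{-1/10})$ from $L^2$ to $L^4$. Take a Schwartz function $\chi$ with $0\le\hat\chi\le1$ and $\hat\chi=1$ on the difference set of the bounded set $\{|P|\le R\}$, and let $w_n=\chi*u_n$. Then $\|B(u_n)-B(w_n)\|\lesssim R^{-1/10}$. The hypothesis gives $\|w_n\|_\infty\to0$, and so $\|w_n\|_4\to0$.

Define $B^0$ like $B$, with $P^0=\eta+2k\xi$ in place of $P$. It obeys the same Schatten bounds. Let $\Pi$ be the Fourier projection onto $\{|P^0|\le\varepsilon\}$. Off this set both symbols are bounded below. Hence $B(w_n)$ and $B^0(w_n)$ differ from their compressions by $\Pi$ by $O_\varepsilon(\|w_n\|_4)$. The two compressions differ by $O(\varepsilon)$, since $P/P^0=1+O(\varepsilon)$ on the set. Therefore
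\[
\limsup_n\|B(u_n)-B^0(w_n)\|\lesssim R^{-1/10}.
\]
Interpolating with the $\I_{2,\infty}$ bound, the difference is also small in $\I_3$ when $R$ is large.

It remains to show that $\det_3(1-B^0(w))=1$, and we may assume $w\in C_c^\infty$. A nonzero eigenvalue of $B^0(w)$ yields $0\ne m\in L^4$ and $\lambda\in\C$ with $P^0(D)m=\lambda wm$. Now $P^0(D)$ is a Cauchy--Riemann operator in the variable $z_k$, so $P^0(D)g=\lambda w$ has a smooth bounded solution. Then $e^{-g}m$ is entire in $z_k$ and lies in $L^4$, a contradiction. Thus $B^0(w)$ is quasinilpotent, and its determinant is one.
\end{proof}

The integer $d$ in the next lemma is the winding number of Villarroel and Ablowitz \cite{VA}.

\begin{lem}\label{lem:eigen}
Let $k_0\notin\R$.
\begin{enumerate}
\item If $u\in S^{-2}$, $d\ge1$, and $0\ne m\in S^{-d}$ solves $L_{k_0}(u)m=0$, then $k_0$ has multiplicity at least $d$.
\item If $u\in C_c^\infty$ and $0\ne m\in\ker L_{k_0}(u)$, then $m$ is smooth and $m=z_{k_0}^{-d}(c+S^{-1})$ for some integer $d\ge1$ and some $c\ne0$.
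\end{enumerate}
\end{lem}

\begin{proof}
(i) We have $L_k(u)(e^{\theta_{k_0}-\theta_k}m)=0$ for all $k$. The Taylor coefficient of order $l$ of $e^{\theta_{k_0}-\theta_k}m$ at $k_0$ lies in $S^{l-d}$. Those with $l<d$ form a Jordan chain in $\mathcal X$.

(ii) Put $g=um$, so that $\hat m=\hat g/P_{k_0}$. Since $|P_{k_0}|\gtrsim|(\xi,\eta)|^{1/2}$ at infinity, a bootstrap shows that $m$ is smooth, and so $g\in C_c^\infty$. Write $\hat g=g_0(\xi)+P_{k_0}g_1$, where $g_0(\xi)=\hat g(\xi,-\xi^2-2k_0\xi)$ and $g_1$ are entire. Modulo Schwartz functions, $\hat m$ equals $g_0/P_{k_0}$ cut off near the origin.

If $g_0\equiv0$, then $m$ is Schwartz, which contradicts (i). Otherwise $g_0=c_0\xi^{d-1}+O(\xi^d)$ with $c_0\ne0$. Then $g_0/P_{k_0}=c_0\xi^{d-1}/(\eta+2k_0\xi)+b$, where $|\nabla^nb|\lesssim|(\xi,\eta)|^{d-1-n}$ near the origin. The first term is the Fourier transform of a nonzero multiple of $\p_x^{d-1}z_{k_0}^{-1}$, and $b$ contributes an element of $S^{-d-1}$.
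\end{proof}

\subsection{The B\"acklund transformation}
We use the binary Darboux transformation \cite{MS}.

\begin{defn}[B\"acklund transform]\label{def:B}
Let $v\in S^{-2}$ and $\sigma=\pm1$, and let $\lambda_1,\dots,\lambda_N$ be distinct, with $\sigma\im\lambda_j>0$. Let $m_j$ be smooth solutions of $L_{\lambda_j}(v)m_j=0$ such that $m_j=z_{\lambda_j}^{-d_j}(c_j+S^{-1})$, where $d_j\in\mathbb Z$ and $c_j\ne0$. Form the row vector $\Psi=(e^{\theta_{\lambda_j}}m_j)_j$, and set
\[
T=\int_{\sigma(x'-x)>0}\Psi^*\Psi\,dx',\qquad
\wt v=v+2\p_x^2\log\det T,\qquad
\wt\Psi=\Psi T^{-1}=:(e^{\theta_{\bar\lambda_j}}\wt m_j)_j .
\]
We write $\mathbf B(v,m)=(\wt v,\wt m)$.
\end{defn}

\begin{lem}[B\"acklund identities]\label{lem:B}
The matrix $T$ is positive definite, $\wt v\in S^{-2}$, and $L_{\bar\lambda_j}(\wt v)\wt m_j=0$. Moreover $\wt m_j=z_{\bar\lambda_j}^{d_j}(\wt c_j+S^{-1})$ with $\wt c_j\ne0$. Finally, $\mathbf B(\wt v,\wt m)=(v,m)$ and
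\begin{equation}\label{shift}
M(\wt v)=M(v)-16\pi\sum_jd_j|\im\lambda_j| .
\end{equation}
\end{lem}

\begin{proof}
\emph{Asymptotics.} We have $T_{jl}=\overline{e^{\theta_{\lambda_j}}}\,\Omega_{jl}\,e^{\theta_{\lambda_l}}$ and $\wt m=m\Omega^{-1}$, where
\[
\Omega_{jl}=\int_{\sigma s>0}e^{i(\lambda_l-\bar\lambda_j)s}(\bar m_jm_l)(x+s,y)\,ds .
\]
One integration by parts gives $\Omega=Z^*(\mathsf C+S^{-1})Z$. Here $Z=\operatorname{diag}(c_jz_{\lambda_j}^{-d_j})$, and $\mathsf C_{jl}=i\sigma/(\lambda_l-\bar\lambda_j)$ is a positive definite Gram matrix. Thus $T>0$ for large $|X|$, and hence everywhere because $T$ is monotone in $x$. Also
\begin{equation}\label{phi}
\varphi:=\log\det\Omega=-\sum_jd_j\log|z_{\lambda_j}|^2+\text{const}+S^{-1},
\end{equation}
and $\log\det T-\varphi$ is linear in $X$. So $\wt v\in S^{-2}$.

The asymptotics of $\wt m_j$ hold with $\wt c_j=b_j/\bar c_j$, where $b\mathsf C=(1,\dots,1)$. The rational function $1-\sum_ji\sigma b_j/(\lambda-\bar\lambda_j)$ vanishes at every $\lambda_l$, so it equals $\prod_l(\lambda-\lambda_l)/(\lambda-\bar\lambda_l)$. Hence $b_j\ne0$.

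\emph{The equation.} Let $\mathcal L=i\p_y+\p_x^2$ and $w=\p_x\log\det T=-\sigma\wt\Psi\Psi^*$. From $\mathcal L\Psi=-v\Psi$ we get
\[
T_x=-\sigma\Psi^*\Psi,\qquad T_y=-i\sigma(\Psi^*\Psi_x-\Psi_x^*\Psi),\qquad \mathcal LT=-2\sigma\Psi_x^*\Psi .
\]
Applying $\mathcal L$ to $\Psi=\wt\Psi T$ gives $-v\Psi=(\mathcal L\wt\Psi)T+2w_x\Psi$, that is, $\mathcal L\wt\Psi=-\wt v\wt\Psi$. Further, $(T^{-1})_x=\sigma\wt\Psi^*\wt\Psi$, and $T^{-1}\to0$ as $\sigma x\to-\infty$. So $T^{-1}$ is the Gram matrix attached to $(\wt v,\wt m)$, and $\mathbf B(\wt v,\wt m)=(v,m)$.

\emph{The mass.} Put $A=\Psi_x\wt\Psi^*$. The formulas for $T_x$ and $T_y$ give $\re A=-\frac\sigma2(w_x+w^2)$ and $\p_y\log\det T=2\sigma\im A$. The equations for $\Psi$ and $\wt\Psi$, together with $\Psi\wt\Psi_x^*=-\sigma w_x-A$, give
\[
A_y=\p_x\bigl(\Psi_y\wt\Psi^*-i\Psi_x\wt\Psi_x^*\bigr)-i(2w_xA-\sigma vw_x).
\]
Taking imaginary parts, we find
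\[
\wt v^2-v^2=4vw_x+4w_x^2=2\varphi_{yy}-\p_x\mathcal R,\qquad
\mathcal R=4\sigma\im\bigl(\Psi_y\wt\Psi^*-i\Psi_x\wt\Psi_x^*\bigr)+\tfrac43w^3 .
\]
By the asymptotics, $\mathcal R\in\text{const}+S^{-1}$, so $\int\p_x\mathcal R\,dx=0$ for each $y$. Therefore
\[
M(\wt v)-M(v)=\lim_{Y\to\infty}2\int\bigl(\varphi_y(x,Y)-\varphi_y(x,-Y)\bigr)\,dx .
\]
We have $\mathrm{p.v.}\int\p_y\log|z_\lambda|^2\,dx=4\pi|\im\lambda|\sgn y$, and the remainder in \eqref{phi} contributes $O(1/Y)$. This proves \eqref{shift}.
\end{proof}

\begin{lem}\label{lem:lumps}
\begin{enumerate}
\item Suppose that the $\omega_j=\bar k_j$ in \eqref{gram} are distinct, and let $n_j=\deg q_j$. Then $Q\in S^{-2}$, $M(Q)=16\pi\sum n_j\im k_j$, and $k_j$ has multiplicity at least $n_j$.
\item Let $\bk^n\to\bk$, where $\bk$ has distinct entries. Suppose that $\gamma_j^n\to\gamma_j$ for $j\in J$ and $\gamma_j^n\to\infty$ for $j\notin J$. Then $Q_{\bk^n,\gamma^n}\wto Q_{\bk_J,\gamma_J+\tau}$ in $L^2$, where $\tau\in\C^J$ depends only on $\bk$ and $J$. The limit is $0$ if $J$ is empty. If $J=\{1,\dots,N\}$, then $\tau=0$ and the convergence is strong.
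\end{enumerate}
\end{lem}

\begin{proof}
For (i), apply Lemma \ref{lem:B} with $v=0$, $\sigma=-1$, $d_j=-n_j$, and then Lemma \ref{lem:eigen}(i).

For (ii), note that the Gram matrix is obtained by applying the functionals $\ell_j=(\gamma_j-i\p_\omega)|_{\omega_j}$ and their conjugates to the kernel $\overline{e^{\theta_\omega}}e^{\theta_{\omega'}}/(i(\omega'-\bar\omega))$. For $l\notin J$, divide $\ell_l$ by $\gamma_l^n$; it then converges to evaluation at $\omega_l$. The Gram determinants converge locally uniformly to a positive limit, and the masses are bounded, so the functions $Q_{\bk^n,\gamma^n}$ converge weakly.

Taking the Schur complement with respect to evaluation at $\omega_l$ multiplies the kernel by $\overline{b_l(\omega)}b_l(\omega')$, where $b_l=(\omega-\omega_l)/(\omega-\bar\omega_l)$. This shifts $\gamma_j$ by $-i(b_l'/b_l)(\omega_j)$. The last assertion holds because the masses converge.
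\end{proof}

\subsection{The Jost functions}

\begin{lem}\label{lem:jost}
Let $\omega$ range over a neighborhood of a closed disc in $\C^-$. There is $\delta_*>0$ such that the following holds when $\|v\|_2\le\delta_*$.
\begin{enumerate}
\item The solutions of $L_\omega(v)\mu=0$ in $\jb XL^6$ are the multiples of one function $\mu_0(\omega)$. This function is holomorphic in $\omega$, and for each $R$,
\[
\operatorname*{ess\,sup}_{|y|\le R}\bigl\|\jb x^{-2}(\mu_0(\omega)-1)\bigr\|_{L^2_x}\lesssim_R\|v\|_2 .
\]
\item If also $v\in L^{3/2}$, then each solution $n\in z_\omega+L^\infty$ of $L_\omega(v)n=0$ has the form $e^{\theta_\omega}n=c\,(\gamma-i\p_\omega)(e^{\theta_\omega}\mu_0)$ with $c\ne0$ and $\gamma\in\C$.
\end{enumerate}
\end{lem}

\begin{proof}
We may shrink the neighborhood so that its closure is compact in $\C^-$. Let $G$ be the convolution kernel of $1/P_\omega$. By residues, its Fourier transform in $x$ is
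\[
\mathcal F_xG(\xi,y)=i\sgn(y)\,\mathbf 1_{\{\xi y\im\omega<0\}}\,e^{-iy(\xi^2+2\omega\xi)},
\qquad |\mathcal F_xG|\le e^{-c|\xi y|}.
\]
A kernel $F$ with $\|F(\cdot,y)\|_{L^2_x}\lesssim|y|^{-1/2}$ maps $L^{3/2}$ to $L^6$, by Young's inequality in $x$ and the Hardy--Littlewood--Sobolev inequality in $y$. In particular, $G$ does.

Let $\beta\in C_c^\infty(\R)$ equal one on $[-1,1]$, and let $\hat\chi=\beta(\xi)\beta(\eta)$. Split $G=G_1+G_2$ with $G_1=\chi*G\in S^{-1}$. The symbol of $G_2$ is $(1-\beta(\xi))/P_\omega+\beta(\xi)(1-\beta(\eta))/P_\omega$. For the first term we use the formula for $\mathcal F_xG$. The inverse transform in $\eta$ of the second term is bounded and rapidly decreasing in $y$, together with its $\xi$-derivative. Thus
\[
|\mathcal F_xF(\xi,y)|\lesssim(1+|y|+|\xi y|)^{-1}\qquad\text{for }F\in\{G_2,\,xG_2,\,yG_2\}.
\]
These three kernels therefore map $L^{3/2}$ to $L^6$. Since $\mathcal F_xF\in L^3_yL^6_\xi$, the Hausdorff--Young inequality shows that they also map $L^{3/2}$ to $L^\infty_yL^2_x$.

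Let $\ell(\mu)=(\chi*\mu)(0)$ and $G^\sharp f=G*f-\ell(G*f)$ for $f\in C_c^\infty$. We claim that
\begin{equation}\label{sharp}
\|\jb X^{-1}G^\sharp f\|_6+\operatorname*{ess\,sup}_{|y|\le R}\|\jb x^{-2}G^\sharp f\|_{L^2_x}\lesssim_R\|\jb X^{-1}f\|_{3/2}.
\end{equation}
For $G_2*f$, write $f=f_0+xf_1+yf_2$ with $|f_j|\le\jb X^{-1}|f|$. Then use $G_2*(xf_1)=x(G_2*f_1)-(xG_2)*f_1$ and the same identity in $y$. The rest of $G^\sharp$ has the kernel $G_1(X-X')-G_1(-X')$. Separating the cases $|X'|\ge2|X|$ and $|X'|\le2|X|$, we bound it by $C\jb X\jb{X-X'}^{-1}\jb{X'}^{-1}$. Convolution with $\jb X^{-1}$ maps $L^{3/2}$ to $L^6\cap L^\infty$, and \eqref{sharp} follows. We extend $G^\sharp$ by density.

Tempered solutions of $P_\omega(D)f=0$ are polynomials, and the only polynomials in $\jb XL^6$ are constants. So $\mu\in\jb XL^6$ solves $L_\omega(v)\mu=0$ if and only if $\mu=\ell(\mu)+G^\sharp(v\mu)$. By \eqref{sharp} and H\"older's inequality, this equation is solved uniquely by a Neumann series once $\ell(\mu)$ is given. Taking $\ell(\mu_0)=1$ proves (i).

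For (ii), a Neumann series in $L^6$ gives a solution $\mu(\omega)\in1+L^6$ of $\mu=1+G*(v\mu)$, holomorphic in $\omega$. By (i), $\mu=\ell(\mu)\mu_0$, and $\ell(\mu)\ne0$. The function $(z_\omega-i\p_\omega)\mu=-ie^{-\theta_\omega}\p_\omega(e^{\theta_\omega}\mu)$ solves the same equation and differs from $n$ by an element of $\jb XL^6$. By (i), this difference is a multiple of $\mu_0$.
\end{proof}

\subsection{Well-posedness}
Let $E^\infty$ consist of the functions $u$ with $\p_x^nu\in E$ for all $n\ge0$. After a rescaling, \cite[Theorem 1.1]{IKT} reads as follows.

\begin{prop}\label{prop:gwp}
Each $u_0\in E^\infty$ generates a unique solution $u\in C(\R;E^\infty)$ of \eqref{kp}. For every $T>0$, the solution map extends continuously to a map from $E$ to $C([-T,T];E)$, and $M$ and $H$ are conserved.
\end{prop}

\section{Spectral analysis}\label{sec:spec}

\subsection{Splitting of multiple zeros}

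\begin{lem}\label{lem:split}
Let $\Delta$ be a finite union of discs with disjoint closures in $\C^+$. Let $\mathcal B$ be an open ball of real $L^2$ on which $a$ has no zeros on $\p\Delta$. Then the potentials whose zeros in $\Delta$ are all simple form an open dense subset of $\mathcal B$. Those in $E^\infty$ are dense in $\mathcal B\cap E$ for the norm of $E$.
\end{lem}

\begin{proof}
Openness is clear. In any smaller ball, the number of distinct zeros in $\Delta$ is bounded and lower semicontinuous. So it attains its maximum on an open set, and this set contains some $u\in C_c^\infty$. Near $u$, each zero $k_0(u+h)$ has a constant multiplicity $\nu$, and it is real-analytic in $h$ by the argument principle. We show that $\nu=1$.

Use the notation of Lemma \ref{lem:det}(iii) at $k_0=k_0(u)$, so that $g\le\nu$. Put $F(h)=\det(\jb{hm_j,m_l^*})$. For real $h$ and $t\to0$,
\begin{equation}\label{orders}
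c\,t^gF(h)+O(t^{g+1})=a(k_0;u+th)=(c'+o(1))\bigl(t\,dk_0(h)+O(t^2)\bigr)^\nu,\qquad cc'\ne0 .
\end{equation}
By Lemma \ref{lem:eigen}(ii), a nonzero element of either kernel has no zeros near infinity. Hence we can choose points $X_1,\dots,X_g$ one after another so that both matrices $(m_j(X_l))$ and $(m_j^*(X_l))$ are invertible. Let $h=\sum t_lh_l$, where $h_l$ is a bump function approximating the Dirac mass at $X_l$. As the bumps shrink, the polynomial $F(h)$ in $t_1,\dots,t_g$ converges to a nonzero multiple of $t_1\cdots t_g$.

In particular $F\not\equiv0$. So \eqref{orders} forces $\nu=g$, and $F$ is the $g$th power of a linear form. If $g\ge2$, the coefficient of each $t_l^g$ tends to zero. The linear form then tends to zero, a contradiction. Thus $\nu=g=1$.

The discriminant of the zeros in $\Delta$ is therefore a real-analytic function on $\mathcal B$ that is not identically zero. Since $E$ is dense in $L^2$, it cannot vanish on a ball of $E$. The last assertion follows from the density of $E^\infty$ in $E$.
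\end{proof}

From now on, $\df(u,\bk)=M(u)-16\pi\sum\im k_j$ denotes the quantity in Theorem \ref{thm:static}.

\begin{prop}\label{prop:ineq}
Under the hypotheses of Theorem \ref{thm:static}, $\df(u,\bk)\ge0$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:split} and Hurwitz's theorem, we may assume that $u\in C_c^\infty$ and that the $k_j$ are simple. By Lemma \ref{lem:eigen}, the eigenfunctions satisfy the conditions of Definition \ref{def:B} with $d_j=1$. Then \eqref{shift} gives $\df=M(\wt u)\ge0$.
\end{proof}

If $Q\in\M(\bk)$, then Lemma \ref{lem:lumps}(i) and Hurwitz's theorem show that $\bk$ consists of zeros of $a(\cdot;Q)$, and that $\df(Q,\bk)=0$. By Proposition \ref{prop:ineq}, $\bk$ is the complete list of zeros in $\C^+$, with multiplicity.

\subsection{The confluent inverse B\"acklund estimate}
The constant in the next proposition does not depend on the gaps between the zeros.

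\begin{prop}\label{prop:inverse}
Let $K\subset\C^+$ be compact. Let $u\in C_c^\infty$ have distinct simple zeros $k_1,\dots,k_N\in K$, and suppose that $\df=\df(u,\bk)$ is small in terms of $K$. Then there is $\gamma\in\C^N$ such that
\[
|\jb{u-Q_{\bk,\gamma},\Theta}|\le C(N,K,\Theta)\,\df^{1/2}\qquad\text{for all }\Theta\in C_c^\infty(\R^2).
\]
\end{prop}

\begin{proof}
Let $(v,n)=\mathbf B(u,m)$, where the $m_j$ are the eigenfunctions, and let $\omega_j=\bar k_j$. By Lemma \ref{lem:B}, we have $v\in S^{-2}$ and $\|v\|_2^2=\df$, and a nonzero multiple of $n_j$ lies in $z_{\omega_j}+L^\infty$. Fix a circle $\Gamma\subset\C^-$ enclosing the reflection of $K$. By Lemma \ref{lem:jost}(ii) and the identity $\mathbf B(v,n)=(u,m)$,
\[
u=v+2\p_x^2\log\det T,\qquad T=\int_{-\infty}^x\Psi^*\Psi\,dx',\qquad
\Psi_j=(\gamma_j-i\p_\omega)(e^{\theta_\omega}\mu_0)\big|_{\omega_j}
\]
for some $\gamma\in\C^N$. With $p(\omega)=\prod(\omega-\omega_j)$, Cauchy's formula gives
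\begin{equation}\label{contour}
\Psi_j=\frac1{2\pi i}\oint_\Gamma e^{\theta_\omega}\mu_0(\omega)\frac{r_j(\omega)}{p(\omega)^2}\,d\omega,
\end{equation}
where the $r_j$ are linearly independent polynomials of degree less than $2N$. A constant change of basis does not affect $\p_x^2\log\det T$. So we may assume that the coefficient vectors of the $r_j$ are orthonormal. Define $\Psi^0$ and $T^0$ by replacing $\mu_0$ with $1$ in \eqref{contour}. Then $Q_{\bk,\gamma}=2\p_x^2\log\det T^0$.

The matrix $T^0$ is defined and continuous on the compact set of all $(\bk,r_1,\dots,r_N)$ with $\bk\in K^N$ and $r_j$ orthonormal, including those $\bk$ with repeated entries. It is positive definite on this whole set. Indeed, suppose that $\deg r<2N$ and that $\oint e^{\theta_\omega}rp^{-2}\,d\omega$ vanishes for all $x$ in a half-line, at some fixed $y$. Then $rp^{-2}$ has no poles, and so $r=0$. Hence $c_R\le T^0\le C_R$ on $[-R,R]^2$, with constants that depend only on $N$, $K$, and $R$.

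On $\Gamma$ we have $|e^{\theta_\omega}|\lesssim_Re^{cx}$ for $x\le R$ and $|y|\le R$. So Lemma \ref{lem:jost}(i) gives $|T-T^0|\lesssim_R\|v\|_2$ almost everywhere in $[-R,R]^2$. Choose $R$ so that this square contains the support of $\Theta$. If $\|v\|_2$ is small in terms of $R$, then
\[
|\jb{u-Q_{\bk,\gamma},\Theta}|\le\|v\|_2\|\Theta\|_2+2\int\bigl|\log\det T-\log\det T^0\bigr|\,|\Theta_{xx}|\lesssim_\Theta\|v\|_2 .
\]
Otherwise the bound is trivial, since $u$ and $Q_{\bk,\gamma}$ are bounded in $L^2$.
\end{proof}

\subsection{Classification of the extremal potentials}

\begin{proof}[Proof of Theorem \ref{thm:static}\textup{(i)}]
It remains to show that $\df(u,\bk)=0$ implies $u\in\M(\bk)$. By Lemma \ref{lem:split}, there are $u_n\in C_c^\infty$ with $u_n\to u$ in $L^2$ and with distinct simple zeros $\bk^n\to\bk$. Proposition \ref{prop:inverse} gives $\gamma^n$ with $Q_{\bk^n,\gamma^n}\wto u$. Since $M(Q_{\bk^n,\gamma^n})=16\pi\sum\im k_j^n\to M(u)$, the convergence is strong.
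\end{proof}

If $\bk$ has distinct entries, then $\M(\bk)=\{Q_{\bk,\gamma}:\gamma\in\C^N\}$, because by Lemma \ref{lem:lumps}(ii) mass is lost in the limit when some $\gamma_j^n\to\infty$. Moreover, $Q_{\bk,\gamma}$ determines its parameters up to a permutation. Indeed, it determines $\bk$ and, up to constant factors, the eigenfunctions; applying $\mathbf B$ to these returns multiples of the functions $z_{\omega_j}+\gamma_j$.

\begin{prop}\label{prop:cc}
Let $u_n\in L^2$ have zeros $\bk^n$ as in Theorem \ref{thm:static}. Suppose that $\bk^n\to\bk\in(\C^+)^N$ and $\df(u_n,\bk^n)\to0$. Then, along a subsequence,
\begin{equation}\label{clusters}
u_n=\sum_{\alpha=1}^JU_\alpha(\cdot-X_{\alpha,n})+o(1)\quad\text{in }L^2,
\qquad |X_{\alpha,n}-X_{\alpha',n}|\to\infty\quad(\alpha\ne\alpha').
\end{equation}
Here $U_\alpha\in\M(\bk_\alpha)$, and the nonempty lists $\bk_\alpha$ form a partition of $\bk$. Moreover, for every $\varepsilon>0$ and all large $n$ in the subsequence, $u_n$ is within $\varepsilon$ in $L^2$ of a classical $N$-lump whose spectral parameters are within $\varepsilon$ of $\bk$.
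\end{prop}

\begin{proof}
We may assume that $a(\cdot;u_n)\to a_\infty\not\equiv0$. The limit vanishes on $\bk$, with multiplicity. By Lemma \ref{lem:factor}(ii), after translating and passing to a subsequence we have $u_n\wto U\ne0$. Put $u_n'=u_n-U$. By Lemma \ref{lem:factor}(i), we may assume that $a_\infty=a(\cdot;U)\lim a(\cdot;u_n')$. So $\bk$ splits into a list $\bk'$ of zeros of $a(\cdot;U)$ and a list $\bk''$ that is a limit of lists of zeros of $a(\cdot;u_n')$. By Proposition \ref{prop:ineq},
\[
M(U)\ge16\pi\sum\im k_j',\qquad \liminf_nM(u_n')\ge16\pi\sum\im k''_j .
\]
Since $M(U)+M(u_n')\to16\pi\sum\im k_j$, both are equalities. Thus $\bk'$ is nonempty and $U\in\M(\bk')$. If $\bk''$ is empty, then $u_n'\to0$. Otherwise we apply induction on $N$ to $u_n'$. The new centers move away from the first one because $u_n'\wto0$. This proves \eqref{clusters}.

For the last assertion, approximate the $U_\alpha$ by classical multi-lumps $Q_\alpha$. By Lemma \ref{lem:lumps}(ii), we can arrange that all $N$ of their spectral parameters are distinct; call this list $\wt\bk$. Translation by $X$ adds $z_{\omega_j}(X)$ to $\gamma_j$. For $j$ in the $\alpha$th cluster, put $\gamma_j^n=\gamma_j-z_{\omega_j}(X_{\alpha,n})$. By Lemma \ref{lem:lumps}(ii), the constants $\gamma_j$ can be chosen so that $Q_{\wt\bk,\gamma^n}(\cdot+X_{\alpha,n})\wto Q_\alpha$ for every $\alpha$. Since $M(Q_{\wt\bk,\gamma^n})=\sum M(Q_\alpha)$, it follows that $Q_{\wt\bk,\gamma^n}-\sum Q_\alpha(\cdot-X_{\alpha,n})\to0$ in $L^2$.
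\end{proof}

\begin{proof}[Proof of the first assertion of Theorem \ref{thm:static}\textup{(ii)}]
Let $Q\ne0$ be given by \eqref{gram}. Its Gram matrix is positive definite, because a nonzero finitely supported distribution in $\omega$ cannot annihilate $e^{\theta_\omega}$ for all $x$ in a half-line. Perturb the $\omega_j$ so that they become distinct. By Lemma \ref{lem:lumps}(i), the resulting functions have $\df=0$ for lists of fixed length $\sum\deg q_j$, and they converge weakly to $Q$. By \eqref{clusters}, $Q$ is a translate of one of the $U_\alpha$.

Conversely, let $Q=\lim Q_{\bk^n,\gamma^n}$. Group the indices according to the limit of $k_j^n$. For each group, represent the span of the $\Psi_j$ by \eqref{contour} with $\mu_0=1$, using a small circle, the polynomial $p$ of that group, and orthonormal $r_j$. Along a subsequence these data converge. Computing the residues in the limit gives linearly independent functions as in \eqref{gram}, and the Gram determinants converge locally uniformly.
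\end{proof}

\subsection{Uniform nondegeneracy}\label{sec:nondeg}
Fix $N$, a compact set $K\subset\C^+$, and an open disc $\Delta\supset K$ with closure in $\C^+$. For $Q\in\M_n(K)$ with $n\le N$, all zeros of $a(\cdot;Q)$ in $\C^+$ lie in $K$. By compactness and Hurwitz's theorem, $|a(\cdot;Q)|$ is bounded below on $\p\Delta$, uniformly in $Q$. By Lemma \ref{lem:det}(i), such a bound persists for complex $u$ within a fixed distance $2\delta_1$ of any such $Q$. Then $u$ has exactly $n$ zeros in $\Delta$, and their power sums
\[
s_l(u)=\frac1{2\pi i}\oint_{\p\Delta}k^l\,\frac{\p_ka(k;u)}{a(k;u)}\,dk
\]
are bounded holomorphic functions of $u$.

Let $\mathcal U$ be the real $\delta_1$-neighborhood of $\bigcup_{n\le N}\M_n(K)$. By Cauchy's estimates, each derivative of each $s_l$ is bounded on $\mathcal U$. In particular, the monic polynomial whose roots are the zeros in $\Delta$ is Lipschitz on every ball in $\mathcal U$, with a uniform constant. Put
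\[
\mathcal D(u)=M(u)-16\pi\im s_1(u),\qquad u\in\mathcal U .
\]
By Theorem \ref{thm:static}(i), $\mathcal D\ge0$, and near $\M_n(K)$ its zero set is $\M_n$. Hence $\mathcal D'(Q)=0$ and $\mathcal D''(Q)\ge0$ for $Q\in\M_n(K)$, and uniformly in such $Q$,
\begin{equation}\label{taylor}
\mathcal D(Q+h)=\tfrac12\mathcal D''(Q)[h,h]+O(\|h\|_2^3).
\end{equation}
Let $\mathcal N(Q)=\ker\mathcal D''(Q)$.

\begin{lem}\label{lem:hess}
Let $Q_n\in\M_N(K)$ have the decomposition \eqref{clusters}. Let $h_n$ be bounded in $L^2$, with $h_n(\cdot+X_{\alpha,n})\wto h_\alpha$, and put $e_n=h_n-\sum h_\alpha(\cdot-X_{\alpha,n})$. Then
\[
\mathcal D''(Q_n)[h_n,h_n]=\sum_\alpha\mathcal D''(U_\alpha)[h_\alpha,h_\alpha]+2\|e_n\|_2^2+o(1).
\]
\end{lem}

\begin{proof}
Fix a small real $t$. Applying Lemma \ref{lem:factor}(i) once for each cluster gives
\[
a(\cdot;Q_n+th_n)=a(\cdot;te_n)\prod_\alpha a(\cdot;U_\alpha+th_\alpha)+o(1).
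\]
The factor $a(\cdot;te_n)$ is close to one on $\overline\Delta$. Hence $s_1(Q_n+th_n)\to\sum s_1(U_\alpha+th_\alpha)$. The mass decouples as well, so
\[
\mathcal D(Q_n+th_n)=\sum_\alpha\mathcal D(U_\alpha+th_\alpha)+t^2\|e_n\|_2^2+o(1).
\]
Insert \eqref{taylor}, divide by $t^2$, and let first $n\to\infty$ and then $t\to0$.
\end{proof}

Taking $Q_n=Q$ and $h_n\wto0$, we see that $\mathcal D''(Q)-2\operatorname{Id}$ is compact. So $\mathcal N(Q)$ is finite-dimensional. The next proposition completes the proof of Theorem \ref{thm:static}(ii).

\begin{prop}\label{prop:MB}
Near any $Q\in\M_N(K)$, the set $\M_N$ is a real-analytic submanifold of $L^2$ of dimension $4N$. Its tangent space at $Q$ is $\mathcal N(Q)$.
\end{prop}

\begin{proof}
Let $d=\dim\mathcal N(Q)$. Choose real $\Theta_1,\dots,\Theta_d\in C_c^\infty$ such that $\varpi=(\jb{\cdot,\Theta_j})_j$ maps $\mathcal N(Q)$ isomorphically onto $\R^d$. Then $\mathcal D''(Q)$ is coercive on $\ker\varpi$. By the implicit function theorem, for small $b\in\R^d$ the restriction of $\mathcal D$ to $\{\varpi(u-Q)=b\}$ has a unique critical point $U(b)$ near $Q$. This point is analytic in $b$, and $U'(0)$ has range $\mathcal N(Q)$. So $f(b)=\mathcal D(U(b))$ is analytic and is $O(|b|^3)$. Every zero of $\mathcal D$ near $Q$ is a critical point, and so it has the form $U(b)$.

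We claim that $f\equiv0$. For small $b\ne0$, Lemma \ref{lem:split} provides $u_b\in C_c^\infty$ with simple zeros in $\Delta$ and $\|u_b-U(b)\|_2\le|b|^3$. Then $\mathcal D(u_b)\lesssim|b|^3$. Proposition \ref{prop:inverse} gives a classical $N$-lump $Q_b$ with the same zeros such that
\[
|\jb{u_b-Q_b,\Theta}|\lesssim_\Theta|b|^{3/2}.
\]
As $b\to0$ we have $Q_b\wto Q$ and $M(Q_b)\to M(Q)$, so $Q_b\to Q$. Hence $Q_b=U(b')$ with $f(b')=0$ and $|b'-b|\lesssim|b|^{3/2}$. Suppose that $f\not\equiv0$. Let $f_\nu$ be its nonzero homogeneous part of lowest degree, and choose $e$ with $f_\nu(e)\ne0$. Taking $b=te$ gives $0=t^{-\nu}f(b')\to f_\nu(e)$ as $t\to0$, a contradiction.

Thus, near $Q$, the set $\M_N$ is the $d$-dimensional graph $\{U(b)\}$. This graph contains a classical $N$-lump. All nearby points of the graph have simple zeros, so they are classical too. Consider the smooth map $(\bk,\gamma)\mapsto\varpi(Q_{\bk,\gamma}-Q)$ of $4N$ real variables. Its range contains an open subset of $\R^d$, so $d\le4N$ by Sard's theorem. It is injective near the parameters of the chosen lump, so $d\ge4N$ by invariance of domain.
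\end{proof}

\begin{prop}\label{prop:coercive}
There is $c=c(N,K)>0$ such that $\mathcal D''(Q)[h,h]\ge c\|h\|_2^2$ for all $Q\in\M_N(K)$ and all $h\perp\mathcal N(Q)$.
\end{prop}

\begin{proof}
Suppose not. Since $\dim\mathcal N(Q)=4N$, there are $Q_n\in\M_N(K)$ and orthonormal families $h_n^0,\dots,h_n^{4N}$ with $\mathcal D''(Q_n)[h_n^j,h_n^j]\to0$. Apply Proposition \ref{prop:cc} to $Q_n$, and pass to a subsequence along which $h_n^j(\cdot+X_{\alpha,n})\wto h_\alpha^j$. By Lemma \ref{lem:hess}, $h_\alpha^j\in\mathcal N(U_\alpha)$ and $e_n^j\to0$. So the $4N+1$ vectors $(h_\alpha^j)_\alpha$ are orthonormal in $\bigoplus_\alpha\mathcal N(U_\alpha)$. But if $N_\alpha$ is the length of $\bk_\alpha$, this space has dimension $\sum4N_\alpha=4N$ by Proposition \ref{prop:MB}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:static}\textup{(iii)}]
Let $K_1\subset\C^+$ be a compact neighborhood of $K$, and apply the constructions of this subsection to $K_1$. Let $\varepsilon>0$ be small. If $\delta_0$ is small enough, Proposition \ref{prop:cc} shows that $u$ is within $\varepsilon$ of $\M_N(K_1)$. Then $\bk$ is the full list of zeros of $u$ in $\Delta$, and $\mathcal D(u)=\df$. Every $Q\in\M_N$ with $\|u-Q\|_2\le2\varepsilon$ satisfies $|p_Q-p_\bk|\lesssim\|u-Q\|_2$, and therefore lies in $\M_N(K_1)$.

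The distance from $u$ to $\M_N$ is attained. To see this, apply Proposition \ref{prop:cc} to a minimizing sequence. If a center $X_{\alpha,n}$ escaped to infinity, the squared distance would be at least $M(U_\alpha)\ge16\pi\min_{K_1}\im k$, which is impossible for small $\varepsilon$. So a subsequence converges in $L^2$.

Let $Q$ be a nearest point, and put $h=u-Q$. By Proposition \ref{prop:MB}, $h\perp\mathcal N(Q)$. Then \eqref{taylor} and Proposition \ref{prop:coercive} give
\[
\df=\mathcal D(Q+h)\ge\tfrac c2\|h\|_2^2-C\|h\|_2^3\ge\tfrac c4\|h\|_2^2 .\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

We begin with the conservation of the zeros, first for smooth solutions and then for all solutions in $E$.

\begin{prop}\label{prop:iso}
Let $u\in C(\R;E)$ be a solution given by Proposition \ref{prop:gwp}. The zeros of $a(\cdot;u(t))$ in $\C^+$, and their multiplicities, do not depend on $t$.
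\end{prop}

\begin{proof}
Suppose first that $u\in C(\R;E^\infty)$ and that $k$ is a simple zero at some time. Let $m\in\ker L_k(u)$ and $m^*\in\ker L_{\bar k}(u)$ be nonzero. All $x$-derivatives of $u$ lie in $L^2\cap L^\infty$, and $\xi/P_k$ is bounded. So induction from $P_k(D)m=um$ gives $\p_x^n\nabla m\in L^2$ for all $n\ge0$. Since $m\in L^4$, it follows that $\p_x^nm\in L^4\cap L^\infty$. The same holds for $m^*$.

Put $\psi=e^{\theta_k}m$ and $\phi=e^{-\theta_k}\overline{m^*}$. Then
\[
i\psi_y+\psi_{xx}+u\psi=0,\qquad -i\phi_y+\phi_{xx}+u\phi=0 .
\]
Any product of a derivative of $\psi$ and a derivative of $\phi$, with at most one $y$-derivative in total, lies in $L^2$. In particular $\rho=\psi\phi\in H^1$.

We have $u\in C(\R;H^1)\cap C^1(\R;H^{-1})$, so $\|u(t+s)-u(t)\|_2^2=o(s)$ by interpolation. By Lemma \ref{lem:det}(iii), the zero is therefore differentiable in $t$. Its derivative is a multiple of
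\[
\mathcal I=\int u\rho_{xxx}+3u^2\rho_x-3(\p_x^{-1}u_y)\rho_y,
\]
which is the pairing of $u_t$ with $\rho$. Let $j=\psi_x\phi-\psi\phi_x$ and $W=\psi_{xxx}\phi+\psi\phi_{xxx}$. The equations give
\[
\rho_y=ij_x,\qquad 3j_y=i(4W-\rho_{xxx}+6u_x\rho).
\]
So the last term of $\mathcal I$ equals $-3i\int uj_y$, and $\mathcal I=4\int uW$. Using the equations once more,
\[
uW=i\p_y(\psi_{xxx}\phi)-\p_x\bigl[\psi_{xx}\phi_{xx}+i(\psi_{xxy}\phi-\psi_{xy}\phi_x+\psi_y\phi_{xx})\bigr].
\]
This is the divergence of an $L^2$ vector field, and it is integrable. Test it against a cutoff at scale $R$, whose gradient is bounded in $L^2(\R^2)$ and supported where $|X|\approx R$. Letting $R\to\infty$ gives $\mathcal I=0$. Thus simple zeros do not move.

Now let $u_0\in E$ and $k_0\in\C^+$. Take a closed disc around $k_0$ that contains no zero of $a(\cdot;u_0)$ except possibly $k_0$. By Proposition \ref{prop:gwp}, there is $t_0>0$ such that no zero meets the boundary circle for $|t|\le t_0$, for all data near $u_0$ in $E$. By Lemma \ref{lem:split}, $u_0$ is a limit in $E$ of data in $E^\infty$ whose zeros in the disc are simple. These zeros are constant for $|t|\le t_0$. Passing to the limit, we find that the order of vanishing of $a(\cdot;u(t))$ at $k_0$ is locally constant in $t$, and hence constant.
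\end{proof}

In the setting of Section \ref{sec:nondeg}, define
\[
\mathcal K(u)=H(u)-32\pi\im s_3(u),\qquad u\in\mathcal U\cap E .
\]

\begin{lem}\label{lem:energy}
We have $\M_N\subset E$, and each element of $\M_N$ is a limit in $E$ of classical $N$-lumps. There is a constant $c_N$ such that, for $Q\in\M_N(K)$ and $h\in E$ with $\|h\|_2\le\delta_1/2$,
\begin{equation}\label{K}
\tfrac14\|h\|_E^2-C\|h\|_2^2\le\mathcal K(Q+h)-c_N\le C\|h\|_E^2,\qquad C=C(N,K).
\end{equation}
\end{lem}

\begin{proof}
\emph{Step 1: classical multi-lumps are critical points of $\mathcal K$.} Let $Q=Q_{\bk,\gamma}=2\varphi_{xx}$. We use the notation of Lemma \ref{lem:B} with $v=0$ and $\sigma=-1$. Put $\zeta_l=z_{\omega_l}+\gamma_l$. Then $\det\Omega$ is a polynomial in the $\zeta_l$ and $\bar\zeta_l$, of degree one in each variable, with top term $\det\mathsf C\prod|\zeta_l|^2$. Its coefficients depend smoothly on $\bk$ and on nothing else. It follows that $Q$ depends smoothly on $(\bk,\gamma)$ in $E$, and that
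\[
\rho_j:=\p_x\p_{\gamma_j}\varphi=-z_{\omega_j}^{-2}+S^{-3}.
\]
In particular, the $2N$ functions $\rho_j$, $\bar\rho_j$ are linearly independent.

Let $e_j=e^{\theta_{\omega_j}}$ and $V=\int_{-\infty}^x\Psi^*e_j\,dx'$. Then $\p_{\gamma_j}\varphi=(T^{-1}V)_j$, and so
\[
\rho_j=\overline{\wt\Psi_j}\,(e_j-\wt\Psi V).
\]
Since $V_x=\Psi^*e_j$ and $\mathcal LV=2\Psi_x^*e_j$, we have $\mathcal L(\wt\Psi V)=-Q\wt\Psi V+Qe_j$. Thus $e_j-\wt\Psi V=e_jm_j^*$, where $L_{\bar k_j}(Q)m_j^*=0$ and $\rho_j=\overline{\wt m_j}\,m_j^*$. The asymptotics of $\rho_j$ and $\wt m_j$ show that $0\ne m_j^*\in S^{-1}$. By Lemma \ref{lem:det}(iii), $dk_j(Q)h=\beta_j\int h\bar\rho_j$ for some $\beta_j\in\C$.

Translation in $x$ adds the same real number to every $\gamma_j$, so $Q=4\sum\re\bar\rho_j$. On the other hand, $\mathcal D'(Q)=0$ says that $2Q=16\pi\sum\im(\beta_j\bar\rho_j)$. By linear independence, $\beta_j=i/(2\pi)$.

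Equation \eqref{kp} reads $u_t=\p_xH'(u)$, and here $H'(Q)=-Q_{xx}+6\varphi_{yy}-3Q^2\in L^2$. Since $\dot\gamma_j=12\omega_j^2$, we obtain
\[
H'(Q)=2\varphi_{xt}=48\sum_j\re(k_j^2\bar\rho_j)=96\pi\sum_j\im(k_j^2\beta_j\bar\rho_j).
\]
The right side is the gradient of $32\pi\sum\im k_j^3$, so $\mathcal K'(Q)=0$. The parameter set of classical $N$-lumps is connected. Hence $H(Q)-32\pi\sum\im k_j^3$ equals a constant $c_N$ on all of them.

\emph{Step 2: the expansion.} Let $Q$ be a classical $N$-lump, let $\|h\|_2\le\delta_1$, and suppose that the segment from $Q$ to $Q+h$ lies in $\mathcal U$. By Step 1 and the bound on $s_3''$,
\[
\mathcal K(Q+h)-c_N=\tfrac12\|h_x\|_2^2+\tfrac32\|\p_x^{-1}h_y\|_2^2-\int(3Qh^2+h^3)+O(\|h\|_2^2).
\]
The anisotropic Sobolev inequality (see \cite{dBS1}) gives $\|h\|_4^2\lesssim\|h\|_2^{1/2}\|h\|_E^{3/2}$. So the integral is at most
\[
(3\|Q\|_2+\|h\|_2)\|h\|_4^2\le\tfrac14\|h\|_E^2+C\|h\|_2^2
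\]
in absolute value. This proves \eqref{K} for such $Q$ and $h$.

If $Q+h$ is another classical $N$-lump, then \eqref{K} gives $\|h\|_E\lesssim\|h\|_2$. Therefore a sequence of classical $N$-lumps that converges in $L^2$ to a point of $\M_N(K)$ also converges in $E$, and \eqref{K} passes to the limit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $K_1\subset\C^+$ be a compact neighborhood of $K$, and define $\Delta$, $\mathcal D$, and $\mathcal K$ using $K_1$. In both cases $\|u_0-Q_0\|_2\le\delta$. For small $\delta_0$, the datum $u_0$ has exactly $N$ zeros $\bk$ in $\Delta$, and $|p_\bk-p_{Q_0}|\lesssim\delta$. In particular $\bk\in K_1^N$. By \eqref{taylor},
\[
\df(u_0,\bk)=\mathcal D(u_0)\lesssim\delta^2 .
\]
By Proposition \ref{prop:iso} and conservation of mass, $u(t)$ has the same zeros, and $\df(u(t),\bk)=\df(u_0,\bk)$. Theorem \ref{thm:static}(iii) now provides $Q(t)\in\M_N$ with
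\[
\|u(t)-Q(t)\|_2+|p_{Q(t)}-p_{Q_0}|\lesssim\delta .
\]
This proves the theorem for $\mathcal Y=L^2$. It also shows that $Q(t)\in\M_N(K_1)$ when $\delta_0$ is small.

Let $\mathcal Y=E$. The functional $\mathcal K$ is conserved, by Propositions \ref{prop:gwp} and \ref{prop:iso}. Applying \eqref{K} at $Q(t)$ and at $Q_0$, we obtain
\[
\tfrac14\|u(t)-Q(t)\|_E^2\le\mathcal K(u_0)-c_N+C\|u(t)-Q(t)\|_2^2\lesssim\delta^2 .\qedhere
\]
\end{proof}

\end{document}
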